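\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}

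\title{Deterministic homogenization of fully coupled fast-slow lattices\\ to the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study rings of $N$ interacting fast-slow maps
\[
X_{k+1}(i)=X_k(i)+N^{-1}a\big(u_i(X_k),Y_k(i)\big)\;,\qquad Y_{k+1}(i)=T_{u_i(X_k)}Y_k(i)\;,
\]
where $u_i(X)$ lists the differences between $X(i)$ and its neighbours, and the $T_u$ are expanding interval maps with full branches. Only $Y_0$ is random. Assuming reflection symmetry and linear stability of the averaged flat state, we prove that over $N^3$ iterates the slow variables, corrected by a deterministic speed, converge weakly to the Cole--Hopf solution of the KPZ equation. The noise strength is given by a Green--Kubo formula. The viscosity and the nonlinearity are given by the first and second order response of the fast dynamics.

This takes deterministic homogenization from stochastic differential equations to a singular stochastic PDE. It also proves, for a general class of coupled map lattices, a weak-noise form of Yakhot's prediction that spatially extended chaos generates the KPZ equation.
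\end{abstract}

\section{Introduction}

The subject of this article is the large-scale behaviour of a ring of interacting fast-slow maps. Each site $i\in\Z_N=\Z/N\Z$ carries a slow variable, or height, $X(i)\in\R$ and a fast variable $Y(i)\in\Lambda=[0,1]$. They evolve by
\begin{equation}\label{eq:FS}
X_{k+1}(i)=X_k(i)+N^{-1}a\big(u_i(X_k),Y_k(i)\big)\;,\qquad Y_{k+1}(i)=T_{u_i(X_k)}Y_k(i)\;.
\end{equation}
Here $u_i(X)=(X(i+j)-X(i))_{1\le|j|\le R}$ for a fixed range $R$, the function $a$ is smooth, and $T_u$ is a smooth family of expanding maps. The rule is deterministic, local, and the same at all sites and times. It is fully coupled: the fast variables move the heights, and the heights change the fast maps. Randomness enters once, through $Y_0$.

Theorem~\ref{thm:main} states that, for suitable constants $C_N$, the field $X_{tN^3}(xN)-C_Nt$ converges in law, uniformly in space and time, to the solution of the Kardar--Parisi--Zhang equation~\cite{KPZ}
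\begin{equation}\label{eq:KPZ}
\partial_th=\nu\,\partial_x^2h+\lambda(\partial_xh)^2+\sigma\dot W
\end{equation}
on the circle $\T=\R/\Z$. Here $\dot W$ is space-time white noise, and $\nu,\lambda,\sigma$ are explicit.

Two lines of work lead to this problem. The first is deterministic homogenization, developed by Melbourne \& Stuart~\cite{MS} and Kelly \& Melbourne~\cite{KM16,KM17}, and brought to optimal moment assumptions by Chevyrev \emph{et al.}~\cite{CFKMZ} and Korepanov \emph{et al.}~\cite{KKM}. There a slow variable of fixed dimension converges to an It\^o diffusion. The fast dynamics may be nonuniformly hyperbolic, but it does not feel the slow variable. Feedback is allowed, for uniformly hyperbolic fast dynamics and again in fixed dimension, in work of Dolgopyat~\cite{D}, Dolgopyat \& Liverani~\cite{DL} and De Simoi \& Liverani~\cite{DSL15,DSL18}. Limits with a growing number of sites were obtained by Bricmont \& Kupiainen~\cite{BK} and Canestrari, Liverani \& Olla~\cite{CLO}. In those two works there is no feedback and the limit is the heat equation.

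The second line goes back to Yakhot~\cite{Y}. He predicted that the deterministic Kuramoto--Sivashinsky equation behaves at large scales like~\eqref{eq:KPZ}, with the chaos supplying the noise and turning a negative viscosity into a positive one. The prediction is supported by numerics and renormalization group calculations~\cite{Z,RP,GWC}, and has also been studied for coupled map lattices~\cite{KC}. Rigorous derivations of~\eqref{eq:KPZ}, such as~\cite{BG,DT,HQ,HS,AC}, start from random microscopic dynamics. The closest to our setting is that of Adhikari \& Chatterjee~\cite{AC}, who treat symmetric nearest-neighbour growth rules with small independent noise. Apart from recodings of random models by Bernoulli shifts, we know of no earlier derivation of~\eqref{eq:KPZ} with $\lambda\sigma\ne0$ from a chaotic dynamical system.

Three difficulties have to be met together. The dimension tends to infinity. The time horizon is $N^3$, so the mean effect of one iterate must be known up to $o(N^{-3})$, two orders beyond averaging. Finally, the limit equation is singular, and the gradients are so rough that all terms up to fourth order in $u$ contribute to $C_N$.

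We use standard pairs~\cite{D,DSL15} and perturbed test functions~\cite{PSV} to construct an effective generator for the heights, with error bounds that hold as the dimension grows. The correctors are distributions in the fast variables, in the spirit of~\cite{GL}. We then construct a corrected Cole--Hopf transform on which this generator acts almost linearly. Microscopic Cole--Hopf transforms, exact or approximate, are the method of~\cite{BG,DT,AC}. Our construction needs neither an invariant measure for the lattice nor monotonicity of the rule.

\subsection{Illustrative example}\label{sec:example}

Take $R=1$, write $u=(u^{-1},u^1)$, and fix $\beta\in[0,\frac1{20})$. Let
\begin{equation}\label{eq:example}
\begin{gathered}
a(u,y)=\cos2\pi y-\beta(\sin u^{-1}+\sin u^1)\;,\qquad
T_uy=2y-\frac{s(u)}{2\pi}\sin4\pi y \bmod 1\;,\\
s(u)=\tfrac1{10}\textstyle\sum_{j=\pm1}(1+\sin u^j-\cos u^j)\;.
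\end{gathered}
\end{equation}
If the heights are read modulo $2\pi$, then~\eqref{eq:FS} is a real-analytic map of a $2N$-dimensional torus. We show in Section~\ref{sec:verify} that the limit is
\begin{equation}\label{eq:exlimit}
\partial_th=\big(\tfrac1{20}-\beta\big)\partial_x^2h+\tfrac1{20}(\partial_xh)^2+\tfrac1{\sqrt2}\dot W\;.
\end{equation}
For $\beta=0$ the slow equation contains no interaction between sites, so all three terms in~\eqref{eq:exlimit} are produced by the chaos. For $\beta>0$ the explicit interaction is antidiffusive, and the response of the fast maps reverses the sign of the viscosity, as in Yakhot's picture.

\medskip
Section~\ref{sec:statement} contains the assumptions and the main theorem. The effective generator is constructed in Section~\ref{sec:generator} and the corrected Cole--Hopf transform in Section~\ref{sec:CH}. The theorem is proved in Section~\ref{sec:proof}. Appendix~\ref{app:heat} records heat kernel bounds.

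\section{Fast-slow lattices. Statement of the main result}\label{sec:statement}

Fix $R\ge1$ and let $J=\{j\in\Z:1\le|j|\le R\}$. We write $u=(u^j)_{j\in J}\in\R^J$. In this section, \emph{smooth} means $C^\infty$ with the function and all its derivatives bounded.

\begin{assumption}\label{ass:exp}
The function $a:\R^J\times\Lambda\to\R$ is smooth. There is a finite partition of $\Lambda$ into intervals $\Lambda_\omega$, $\omega\in\Omega$, such that each restriction $T_u|_{\Lambda_\omega}$ extends to a diffeomorphism $\overline{\Lambda_\omega}\to\Lambda$, jointly smooth in $(u,y)$. Moreover $\inf_{u,y}|T_u'y|>1$.
\end{assumption}

Each $T_u$ then has a unique absolutely continuous invariant probability measure $\mu_u$. The functions
\[
\bar a(u)=\int a(u,\cdot)\dd\mu_u\;,\qquad
\sigma^2(u)=\operatorname{Var}_{\mu_u}a(u,\cdot)+2\sum_{m\ge1}\operatorname{Cov}_{\mu_u}\big(a(u,\cdot),a(u,\cdot)\circ T_u^m\big)
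\]
are smooth; see Section~\ref{sec:formal}. Put
\[
\nu_j=\frac{\partial\bar a}{\partial u^j}(0)\;,\qquad \ell(\xi)=\sum_{j\in J}\nu_j(1-\cos j\xi)\;.
\]

\begin{assumption}\label{ass:sym}
\begin{enumerate}[label=(\roman*)]
\item Both $a(u,\cdot)$ and $T_u$ are unchanged when $(u^j)$ is replaced by $(u^{-j})$.
\item There is $c>0$ such that $\ell(\xi)\ge c\xi^2$ for $|\xi|\le\pi$.
\end{enumerate}
\end{assumption}

Condition (ii) says that flat profiles are linearly stable for the averaged equation. For $R=1$ it reads $\nu_1>0$. The coefficients in~\eqref{eq:KPZ} are
\begin{equation}\label{eq:coeffs}
\nu=\frac12\sum_{j\in J}j^2\nu_j>0\;,\qquad
\lambda=\frac12\frac{\dd^2}{\dd p^2}\Big|_{p=0}\bar a\big((jp)_{j\in J}\big)\;,\qquad
\sigma^2=\sigma^2(0)\;.
\end{equation}

We recall the meaning of~\eqref{eq:KPZ}. Let $\theta=\lambda/\nu$ and $f(x)=(e^{\theta x}-1)/\theta$, with $f(x)=x$ if $\theta=0$. For $h_0\in C(\T)$ and a cylindrical Wiener process $W$ on $L^2(\T)$, the It\^o equation
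\begin{equation}\label{eq:SHE}
\dd\Theta=\nu\,\partial_x^2\Theta\dd t+\sigma(1+\theta\Theta)\dd W\;,\qquad\Theta(0)=f(h_0)\;,
\end{equation}
has a pathwise unique continuous solution~\cite{W}. Almost surely $1+\theta\Theta>0$ everywhere (see~\cite{M}, and~\cite{GP} for the circle). The \emph{Cole--Hopf solution} of~\eqref{eq:KPZ} is $h=f^{-1}(\Theta)$.

\begin{thm}\label{thm:main}
Suppose that Assumptions~\ref{ass:exp} and~\ref{ass:sym} hold. Then there are constants
\[
C_N=\bar a(0)N^2+c_1N+O(1)
\]
with the following property. Let $h_0:\T\to\R$ be H\"older continuous of every exponent less than $\frac12$, and let $X_0(i)=h_0(i/N)$. Let the $Y_0(i)$ be independent with a fixed smooth positive density. Define
\[
h_N(t,x)=X_k(i)-C_Nt\qquad\text{for }(t,x)=(k/N^3,i/N)\;,
\]
and extend $h_N$ by bilinear interpolation. Then for every $t_0>0$, as $N\to\infty$, $h_N$ converges in law in $C([0,t_0]\times\T)$ to the Cole--Hopf solution of~\eqref{eq:KPZ} with initial condition $h_0$ and coefficients~\eqref{eq:coeffs}.
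\end{thm}

\begin{rem}
The conclusion implies that $\max|u_i(X_k)|\to0$ in probability, the maximum being over all $i$ and $k\le t_0N^3$. Hence the assumptions are needed only for $u$ near $0$, since one can compose $a$ and $T$ with a symmetric cutoff in $u$. If $\lambda=0$, the limit is the additive stochastic heat equation.
\end{rem}

\begin{rem}
Unlike~\cite{CFKMZ}, we require uniform expansion, so intermittent fast maps are not covered. The theorem also says nothing about the Kuramoto--Sivashinsky equation itself, which has no small parameter.
\end{rem}

\subsection{The limit equation for the illustrative example}\label{sec:verify}

In~\eqref{eq:example} we have $|s|\le(1+\sqrt2)/5<\frac12$, so $\inf|T_u'|>1$. The two halves of $\Lambda$ are full branches, and the symmetry is clear.

The fast map is the doubling map followed by $z\mapsto z-\frac s{2\pi}\sin2\pi z$. Let $\cL_s$ be its transfer operator and $\varrho_s$ its invariant density. At $s=0$ we have $\varrho_0=1$ and $\partial_s\cL_s1=\cos2\pi y$, and $\cL_0$ annihilates $\cos2\pi y$. Differentiating $\cL_s\varrho_s=\varrho_s$ gives $\partial_s\varrho_s|_{s=0}=\cos2\pi y$. Therefore
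\[
\bar a(u)=\tfrac12s(u)+O(s(u)^2)-\beta(\sin u^{-1}+\sin u^1)\;.
\]
It follows that $\nu=\nu_{\pm1}=\frac1{20}-\beta>0$. Since $s(-p,p)=\frac15(1-\cos p)$, we get $\lambda=\frac1{20}$. The functions $\cos(2^{m+1}\pi y)$, $m\ge0$, are orthogonal, so $\sigma^2=\frac12$. This gives~\eqref{eq:exlimit}.

\section{The effective generator}\label{sec:generator}

From now on
\[
\eps=1/N\;,\qquad\kappa=1/100\;,
\]
$N$ is large, and constants $C$ do not depend on $N$. We write $|\cdot|_p$ for the $\ell^p$ norm, $|\cdot|=|\cdot|_\infty$, $|i-j|$ for distance on the ring, and $\partial_i=\partial/\partial X(i)$.

Subtracting a constant from $a$ adds the same linear function of time to all heights and does not affect $Y_k$. We replace $a$ by $a-\bar a(0)-\gamma$, where $|\gamma|\le1$ will be chosen in Section~\ref{sec:CH}, and keep the notation $a$, $\bar a$, $X_k$. Thus $\bar a(0)=-\gamma$. The estimates in this section are uniform in $\gamma$.

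\subsection{Standard pairs}

Define $\omega_k(i)\in\Omega$ by $Y_k(i)\in\Lambda_{\omega_k(i)}$. Let $\cF_k$ be generated by $\omega_0,\dots,\omega_{k-1}$, and write $\E_k=\E[\,\cdot\mid\cF_k]$. Let $Q=\Lambda^{\Z_N}$. For a map $\varphi$ on $Q$, $\|D^j\varphi\|$ denotes the supremum over $Q$ of the multilinear norm of $D^j\varphi$ with respect to $|\cdot|_\infty$.

\begin{lem}\label{lem:pairs}
Let $r\ge1$. There are constants $A_j,\tilde A_j,B_j,\tilde B_j$ such that the following holds for all large $N$ and all $k\ge0$. Conditionally on $\cF_k$, the variable $Y_k$ has a density $\rho$ on $Q$, and $X_k=G(Y_k)$, where
\[
G(y)=X_k^\circ+\eps\,(g_i(y_i))_i+\eps^2\tilde G(y)\;,\qquad
\log\rho(y)=\sum_i\psi_i(y_i)+\tilde\psi(y)\;.
\]
Here $g_i,\tilde G,\tilde\psi$ vanish at $0$, and for $j\ge1$
\begin{align*}
\|D^jg_i\|&\le A_j\quad(j\le r+2)\;,&\|D^j\tilde G\|&\le\tilde A_j\quad(j\le r+1)\;,\\
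\|D^j\psi_i\|&\le B_j\quad(j\le r+1)\;,&\|D^j\tilde\psi\|&\le\tilde B_j\quad(j\le r)\;.
\end{align*}
\end{lem}

\begin{proof}
For $k=0$, the map $G$ is constant and $\rho$ is a product. Assume the claim at time $k$, write $X^\circ=X_k^\circ$, and fix a value $\omega$ of $\omega_k$. Let $S_X:Q\to Q$ be the product of the inverse branches of the maps $T_{u_i(X)}$ with ranges $\overline{\Lambda_{\omega(i)}}$. Let $\mathbf a(X,y)=(a(u_i(X),y_i))_i$. All derivatives of $\mathbf a$ and of $(X,z)\mapsto S_X(z)$ are bounded independently of $N$, and the maps $S_X$ are uniform contractions.

For large $N$ we have $\|D^jG\|\le(A_j+1)\eps$. So the equation $y=S_{G(y)}(z)$ has a unique solution $y=S(z)$ for each $z\in Q$. The map $S$ is a diffeomorphism from $Q$ onto $\prod_i\overline{\Lambda_{\omega(i)}}$, and $Y_k=S(Y_{k+1})$ on $\{\omega_k=\omega\}$. Let $S^\circ=S_{X^\circ}$, which is a product map. Differentiating the equation for $S$ gives
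\[
\|S-S^\circ\|_{C^{r+1}}\le C_A\eps\;,
\]
where $C_A$ depends only on the $A_j$. Hence, for large $N$, we have $\|DS\|,\|DS^\circ\|\le\vartheta<1$, and $\vartheta$ and the bounds on the higher derivatives of $S$ do not depend on the four families of constants.

At time $k+1$ the graph is $G\circ S+\eps\,\mathbf a(G\circ S,S)$, and the density is proportional to $\rho\circ S\,|\det DS|$. They have the required form, where up to additive constants
\begin{align*}
g_i^+&=g_i\circ S_i^\circ+a(u_i(X^\circ),S_i^\circ)\;,\\
\tilde G^+&=\tilde G\circ S+\eps^{-1}\big\{g\circ S-g\circ S^\circ+\mathbf a(G\circ S,S)-\mathbf a(X^\circ,S^\circ)\big\}\;,\\
\psi_i^+&=\psi_i\circ S_i^\circ+\log|DS_i^\circ|\;,\\
\tilde\psi^+&=\tilde\psi\circ S+\sum_i\{\psi_i\circ S_i-\psi_i\circ S_i^\circ\}+\operatorname{tr}\log\big((DS^\circ)^{-1}DS\big)\;.
\end{align*}
In the last line the sum has $N$ terms, each $O(\eps)$ in $C^r$. The matrix logarithm is $O(\eps)$ in $C^r$ as an operator on $\ell^\infty$, and a trace is at most $N$ times this operator norm. As $N\eps=1$, both contributions are bounded.

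Each line therefore has the form $\varphi^+=\varphi\circ(S\text{ or }S^\circ)+\text{source}$, with the source bounded in terms of the constants of the preceding lines. By the chain rule,
\[
\|D^j\varphi^+\|\le\vartheta^j\|D^j\varphi\|+C\sum_{1\le m<j}\|D^m\varphi\|+C\;.
\]
Choose the constants line by line, inductively in $j$, and then take $N$ large.
\end{proof}

In particular $X_k^\circ$ is $\cF_k$-measurable, and
\begin{equation}\label{eq:pairbounds}
|X_k-X_k^\circ|+|X_{k+1}-X_k|\le C\eps\;,\qquad|\tilde\psi|+\sum_i|\partial_{y_i}\tilde\psi|\le C\;.
\end{equation}
Also, the derivatives of $\rho$ up to order $r$ in individual coordinates are bounded by $C\rho$. Hence, for $I\subset\Z_N$ with $|I|\le3$ and for $0\le n\le3$, the functions
\begin{equation}\label{eq:marginal}
y_I\mapsto\int\prod_{m=1}^n(G(y)-X_k^\circ)(l_m)\,\rho(y)\dd y_{I^c}
\end{equation}
are bounded in $C^r(\Lambda^I)$, uniformly in $I$ and in the sites $l_m$.

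\subsection{The formal expansion}\label{sec:formal}

For $|I|\le3$, let $\cL_X$ be the transfer operator of $\prod_{i\in I}T_{u_i(X)}$ on $\Lambda^I$ with respect to Lebesgue measure, and let $\varrho_X$ be the invariant density. We use the classical spectral gap for expanding maps with full branches~\cite{B}: for each $s\ge1$ there are $C$ and $\vartheta<1$, independent of $X$, such that
\[
\big\|\cL_X^m\varphi-\varrho_X\textstyle\int\varphi\big\|_{C^s}\le C\vartheta^m\|\varphi\|_{C^s}\;.
\]
From the formula for $\cL_X$ as a sum over inverse branches, each derivative of $\cL_X$ in the parameters $(u_i)_{i\in I}$ is uniformly bounded from $C^{s'}$ to $C^s$ for some $s'$. The resolvent identity gives the same for $(1-\cL_X)^{-1}$ on functions of zero integral, and so $\varrho_X=1+(1-\cL_X)^{-1}(\cL_X1-1)$ is smooth in the parameters (cf.~\cite{GL}).

A \emph{coefficient on $I$} is a linear functional $g(X)$ on $C^\infty(\Lambda^I)$ that depends only on $(u_i(X))_{i\in I}$, and does so smoothly, with each derivative bounded in the dual of some $C^s(\Lambda^I)$. Functions act by integration. A coefficient on $I$ is regarded as a coefficient on any larger set, constant in the new variables. Define
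\[
\langle Ug,\varphi\rangle=\langle g,\cL_X\varphi\rangle\;,\qquad
\bar g=\langle g,\varrho_X\rangle\;,\qquad
\langle\cR g,\varphi\rangle=\sum_{m\ge0}\big\langle g,\cL_X^m\varphi-\varrho_X\textstyle\int\varphi\big\rangle\;.
\]
Thus $U$ is composition with the frozen fast map, and $\cR g-U\cR g=g-\bar g$. These operations are compatible with enlarging $I$. They preserve the class of coefficients, as do $\partial_l$ and multiplication by $a_i=a(u_i(X),y_i)$, once $i$ has been added to $I$.

Let $\cT$ be the map~\eqref{eq:FS}. Formally $g\circ\cT=\sum_n\eps^n\cK_ng$, where $\cK_0=U$ and
\[
\cK_ng=\frac1{n!}\sum_{i_1,\dots,i_n}a_{i_1}\cdots a_{i_n}\,U(\partial_{i_1}\cdots\partial_{i_n}g)\;.
\]
Given a function $\Phi(X)$, put $\Phi_0=\Phi$ and define, for $j=1,2,3$,
\[
W_j=\sum_{n=1}^j\cK_n\Phi_{j-n}\;,\qquad\cA_j\Phi=\overline{W_j}\;,\qquad\Phi_j=\cR W_j\;.
\]
Each of these is a sum of coefficients times derivatives of $\Phi$; the operations $U$, $\cR$ and averaging act on the coefficients only. By construction,
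\begin{equation}\label{eq:hierarchy}
\sum_{n=0}^j\cK_n\Phi_{j-n}-\Phi_j=\cA_j\Phi\;,\qquad j=1,2,3\;.
\end{equation}
The \emph{effective generator} is $\cA=\cA_1+\eps\cA_2+\eps^2\cA_3$.

\begin{lem}\label{lem:structure}
We have $\cA_j=\sum_{n=1}^j\sum_{i_1,\dots,i_n}c_j^{i_1\dots i_n}\partial_{i_1}\cdots\partial_{i_n}$, with $c_j^{i_1\dots i_n}$ symmetric in the indices, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item Each $c_j^{i_1\dots i_n}$ is a smooth function of $\gamma$ and of the $u_i$ with $i$ within distance $2R$ of $\{i_1,\dots,i_n\}$. Its derivatives are bounded independently of $N$ and of the indices. Each $\cA_j$ commutes with rotations and reflections of $\Z_N$.
\item Writing $\bar a_i=\bar a(u_i)$,
\[
\cA_1=\sum_i\bar a_i\partial_i\;,\qquad
\cA_2=\frac12\sum_i\sigma^2(u_i)\partial_i^2+\frac12\sum_{i,l}\bar a_i\bar a_l\partial_i\partial_l+\sum_ic_2^i\partial_i\;.
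\]
\item Let $n\in\{2,3\}$. If one of $i_1,\dots,i_n$ is at distance greater than $2R$ from all the others, then $|c_3^{i_1\dots i_n}|\le C\max_i|\bar a_i|$.
\end{enumerate}
\end{lem}

\begin{proof}
Each term of $W_j$ is built from $j$ factors $a_l$. The factor $a_l$ comes with a derivative $\partial_l$, which falls either on $\Phi$ or on the coefficient built from the earlier factors. In the second case the term vanishes unless $l$ is within distance $R$ of one of the earlier sites. So each derivative of $\Phi$ is multiplied by boundedly many coefficients, taken from a finite list of types independent of $N$. This and Assumption~\ref{ass:sym}(i) give~(a).

We have $W_1=\sum_ia_i\partial_i\Phi$ and $\Phi_1=\sum_i\cR a_i\,\partial_i\Phi$. The second order part of $W_2$ is
\[
\sum_{i,l}\big(\tfrac12a_ia_l+a_iU\cR a_l\big)\partial_i\partial_l\Phi\;.
\]
The average of the bracket is $\frac12\bar a_i\bar a_l$ for $i\ne l$, and $\frac12(\sigma^2(u_i)+\bar a_i^2)$ for $i=l$. This gives~(b).

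For~(c), consider a term of $W_3$ that contributes to $c_3^{i_1\dots i_n}$. Among its three sites there is a site $i$ that differs from the other two, whose derivative falls on $\Phi$, and such that no derivative falling on a coefficient acts on $u_i$. Indeed, for $n=3$ take the isolated index. For $n=2$ the third site is within distance $R$ of exactly one of $i_1,i_2$, and we take the other. Integration of $y_i$ against $\mu_{u_i}$ commutes with $U$, with $\cR$, and with the other multiplications and derivatives in this term. It leaves the final average unchanged and replaces $a_i$ by $\bar a_i$. So the average of the term is a bounded multiple of $\bar a_i$.
\end{proof}

\subsection{Error estimates}

For $\Phi\in C^4(\R^{\Z_N})$ define
\[
\|\Phi\|_X=\sup_{|X'-X|\le1}\ \sum_{n=1}^4\sum_{i_1,\dots,i_n}|\partial_{i_1}\cdots\partial_{i_n}\Phi(X')|\;.
\]

\begin{prop}\label{prop:generator}
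For large $N$ there is a linear map that assigns to each $\Phi\in C^4(\R^{\Z_N})$ an adapted process $\hat\Phi_k$ with the following properties. Let $\|\Phi\|=\|\Phi\|_{X_k^\circ}$, $w=(\partial_i\Phi(X_k^\circ))_i$ and $p\ge2$. Then
\begin{align}
|\hat\Phi_k-\Phi(X_k)|&\le C\eps N^{\kappa/4}\|\Phi\|\;,\label{eq:gen1}\\
\big|\E_k\hat\Phi_{k+1}-\hat\Phi_k-\eps\,\E_k\cA\Phi(X_k)\big|&\le C\eps^4N^{\kappa/4}\|\Phi\|\;,\label{eq:gen2}\\
\big(\E_k|\hat\Phi_{k+1}-\E_k\hat\Phi_{k+1}|^p\big)^{1/p}&\le C_p\,\eps\big(|w|_2+N^{\kappa/4}|w|_\infty+\eps N^{\kappa/4}\|\Phi\|\big)\;.\label{eq:gen3}
\end{align}
\end{prop}

\begin{proof}
We first turn the distributions $\Phi_j$ into functions. Let $\Pi$ be the orthogonal projection in $L^2(\Lambda^I)$ onto polynomials of degree at most $N^\delta$ in each variable. It acts on coefficients by duality, commutes with $\partial_l$, and is compatible with enlarging $I$. The $C^s$ norms of the Legendre polynomials grow polynomially in the degree, and Legendre coefficients of smooth functions decay rapidly. This has two consequences.
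\begin{itemize}
\item We can fix $\delta>0$ so small that, for each coefficient $g$ occurring in $\Phi_1,\Phi_2,\Phi_3$, the function $\Pi g$ has $C^4$ norm at most $CN^{\kappa/4}$ in $(u,y)$.
\item For each $s$ there is $r$ such that $\|\varphi-\Pi\varphi\|_{C^s}\le CN^{-4}\|\varphi\|_{C^r}$.
\end{itemize}
Only finitely many values of $s$ are needed below, and we apply Lemma~\ref{lem:pairs} with a correspondingly large $r$. Set
\[
\Phi^\Pi=\Phi+\sum_{j=1}^3\eps^j\Pi\Phi_j\;,\qquad\hat\Phi_k=\E_k\Phi^\Pi(X_k,Y_k)\;.
\]
Then~\eqref{eq:gen1} follows from~\eqref{eq:pairbounds}.

\smallskip\noindent
\emph{Proof of~\eqref{eq:gen2}.} By Taylor's formula and~\eqref{eq:hierarchy},
\[
\Phi^\Pi\circ\cT-\Phi^\Pi-\eps\cA\Phi=\sum_{j=1}^3\eps^je_j+O(\eps^4N^{\kappa/4}\|\Phi\|)\;,
\]
where the function $e_j=\sum_{n=0}^j\cK_n\Pi\Phi_{j-n}-\Pi\Phi_j-\cA_j\Phi$ is equal, as a distribution in $y$, to
\begin{equation}\label{eq:ej}
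\sum_{n=0}^{j-1}\cK_n(\Pi-1)\Phi_{j-n}-(\Pi-1)\Phi_j\;.
\end{equation}
The partition does not depend on $u$. So for fixed $y$, $e_j(X,y)$ is $C^{4-j}$ in $X$, and its $X$-derivatives up to this order have $\ell^1$ norm $O(N^{\kappa/4}\|\Phi\|)$. In
\[
\E_ke_j(X_k,Y_k)=\int e_j(G(y),y)\rho(y)\dd y\;,
\]
expand the first argument about $X_k^\circ$ to order $3-j$. The remainder is $O(\eps^{4-j}N^{\kappa/4}\|\Phi\|)$.

By~\eqref{eq:ej}, the Taylor terms form a linear combination, with total weight $O(\|\Phi\|)$, of pairings $\langle g,(\Pi-1)\varphi\rangle$. Here $g$ is a coefficient evaluated at $X_k^\circ$. The function $\varphi$ is obtained from one of the functions~\eqref{eq:marginal} by multiplying by factors $a_i$ and applying $\cL_X$, or derivatives of these in $X$. If $r$ is large enough, each pairing is $O(N^{-4})$. This proves~\eqref{eq:gen2}.

\smallskip\noindent
\emph{Proof of~\eqref{eq:gen3}.} Write $y=Y_k$ and evaluate $u_i$ at $X_k^\circ$. By Lemma~\ref{lem:pairs},
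\[
\Phi^\Pi(X_{k+1},Y_{k+1})=\Phi(X_k^\circ)+\eps\sum_iw_iV_i(y_i)+O(\eps^2N^{\kappa/4}\|\Phi\|)\;,
\]
where $V_i=g_i+a_i+(\Pi\cR a_i)\circ T_{u_i}$. Note that $|V_i|\le CN^{\kappa/4}$.

Let $\E^0$ be expectation under the product density $\rho^0\propto\prod_ie^{\psi_i(y_i)}$. By~\eqref{eq:pairbounds}, $C^{-1}\le\rho/\rho^0\le C$. Put $V_i^\flat=\E^0[V_i\mid\omega_k(i)]$. Then $|V_i^\flat|\le C$, because the contribution of the last term of $V_i$ is $\langle\cR a_i,\Pi\varphi\rangle$ with $\varphi$ bounded in $C^r$. The $V_i^\flat$ are independent under $\rho^0$. By Hoeffding's inequality, $\sum_iw_i(V_i^\flat-\E^0V_i^\flat)$ has norm at most $C_p|w|_2$ in $L^p(\rho^0)$, and hence also in $L^p(\rho)$.

The difference $V_i-V_i^\flat$ has $\rho^0$-mean zero in $y_i$ on each partition interval. Bounding the oscillation of $e^{\tilde\psi}$ in $y_i$ by the integral of its derivative, we obtain
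\[
\big|\E_{k+1}(V_i-V_i^\flat)\big|
=\frac{\big|\E^0[(V_i-V_i^\flat)e^{\tilde\psi}\mid\omega_k]\big|}{\E^0[e^{\tilde\psi}\mid\omega_k]}
\le CN^{\kappa/4}\,\E^0\big[|\partial_{y_i}\tilde\psi|\bigm|\omega_k\big]\;.
\]
By~\eqref{eq:pairbounds}, the right-hand sides sum to $O(N^{\kappa/4})$. So $\hat\Phi_{k+1}$ differs from an $\cF_k$-measurable quantity by at most the right-hand side of~\eqref{eq:gen3} in conditional $L^p$ norm. Centering at most doubles this bound.
\end{proof}

\section{A corrected Cole--Hopf transform}\label{sec:CH}

For functions on $\Z_N$ write
\[
\nabla\varphi(i)=\varphi(i)-\varphi(i-1)\;,\qquad L\varphi(i)=\sum_{j\in J}\nu_j(\varphi(i+j)-\varphi(i))\;,
\]
and let $\Delta$ be the discrete Laplacian. The symbol of $L$ is $-\ell$. Since $\nu_j=\nu_{-j}$, we have $L=\Delta L'$ for a convolution $L'$ of finite range. Put
\[
\zeta=N^{-1/2+\kappa}\;,\qquad\tau=N^{1/4}\;,\qquad Z_i=e^{\theta X(i)}\;,
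\]
and for $M>0$ let
\[
\cX_M=\big\{X:\ |X|\le M+1\;,\ \ |X(i)-X(j)|\le2\zeta|i-j|^{1/2}\text{ for all }i,j\big\}\;.
\]
Constants may now depend on $M$.

\begin{prop}\label{prop:CH}
There are numbers $\gamma=\gamma_1\eps+\gamma_2\eps^2$, with $\gamma_1=c_1+O(\eps)$ and $\gamma_2=O(1)$, and $C^\infty$ functions $\Psi_i(X)$, $i\in\Z_N$, such that the following hold on $\cX_M$ for every $M$.
\begin{enumerate}[label=(\alph*)]
\item $\Psi_i=f(X(i))+O(\zeta^2)$ and $\|\Psi_i\|_X\le C\tau$. Moreover
\[
|\partial_j\Psi_i-1_{i=j}Z_i|\le\zeta\,\varpi(j-i)
\]
for a function $\varpi$, independent of $X$, with $|\varpi|_1\le C$.
\item $\cA\Psi=L\Psi+E^0+\nabla E^1+\Delta E^2$, where
\[
|E^0|\le CN^{-25/12}\;,\qquad|E^1|\le C\zeta^3\;,\qquad|E^2|\le C\zeta^2\;.
\]
\end{enumerate}
\end{prop}

We will take $\Psi_i=f(X(i))+Z_i\chi_i$, with $\chi$ a polynomial in the gradients. We first describe how $\cA$ acts on such functions.

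\subsection{Polynomials in the gradients}

For $b\in\Z_N+\frac12$ let $v_b=X(b+\frac12)-X(b-\frac12)$. On functions of $v$ we have $\partial_i=\partial_{v_{i-1/2}}-\partial_{v_{i+1/2}}$. The reflection $X(i)\mapsto X(-i)$ acts by $v_b\mapsto-v_{-b}$.

Give $v_b$ weight $1$ and $\eps$ weight $2$. A \emph{polynomial of weight $m$} is an expression
\[
F=\sum_{n+2j=m}\eps^j\sum_{b_1,\dots,b_n}K_n(b_1,\dots,b_n)\,v_{b_1}\cdots v_{b_n}
\]
with symmetric kernels $K_n$, which may depend on $N$. Its norm is $\|F\|=\sum_n|K_n|_1$, and $F_i$ denotes its translate by $i$. We call $F$ \emph{local} if all moments $\sum_b|K_n(b)|(1+|b|)^s$ are bounded uniformly in $N$. Since $\eps\le\zeta^2$, we have $|F_i|\le C\|F\|\zeta^m$ on $\cX_M$. Also $\sum_i\|\partial_iF\|\le2m\|F\|$.

Let $\gamma=\gamma_1\eps+\gamma_2\eps^2$ with $\gamma_1,\gamma_2$ bounded. Use the identity $\partial_i(Z_0F)=Z_0(\theta1_{i=0}+\partial_i)F$, and expand the $c_j^{i_1\dots i_n}$ in Taylor series in $(v,\gamma)$. A derivative lowers the weight by at most one. The operator $\eps^{j-1}\cA_j$ contains at most $j$ derivatives, and $\bar a_i=(LX)(i)+O(\zeta^2)$. So no term lowers the weight. For $F$ of weight $m\in\{2,3,4\}$, Lemma~\ref{lem:structure} gives, on $\cX_M$,
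\begin{equation}\label{eq:graded}
\cA(Z_0F)=Z_0\Big(\sum_{j=0}^{4-m}\cB_jF+O(\|F\|\zeta^5)\Big)\;,
\end{equation}
where $\cB_j$ raises the weight by $j$ and $\|\cB_jF\|\le C\|F\|$. The operators $\cB_j$ preserve locality and commute with the reflection. None of $\cB_0,\cB_1,\cB_2$ involves $\gamma_2$. By Lemma~\ref{lem:structure}(b),
\[
\cB_0=B+\frac{\eps\sigma^2}2\sum_i\partial_i^2\;,\qquad B=\sum_b(Lv)_b\,\partial_{v_b}\;.
\]

This is an Ornstein--Uhlenbeck generator, and we diagonalize it by Wick ordering. Let $\Gamma$ be the periodization of the kernel on $\Z$ with symbol $\sigma^2(1-\cos\xi)/\ell(\xi)$. The symbol is smooth by Assumption~\ref{ass:sym}, so $|\Gamma|_1\le C$. Put
\[
D=\frac\eps2\sum_{b,b'}\Gamma(b-b')\partial_{v_b}\partial_{v_{b'}}\;,\qquad\wick F=e^{-D}F\;.
\]
The maps $e^{\pm D}$ are bounded in norm. They preserve weight and locality and commute with the reflection. Since $L\Gamma$ is the kernel of $\frac12\sigma^2\Delta$, we have $[D,B]=-\frac12\eps\sigma^2\sum_i\partial_i^2$, and so $e^D\cB_0e^{-D}=B$. Consequently
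\begin{equation}\label{eq:mehler}
e^{s\cB_0}\,\wick{v_{b_1}\cdots v_{b_n}}=\wick{(e^{sL}v)_{b_1}\cdots(e^{sL}v)_{b_n}}\;.
\end{equation}
By Lemma~\ref{lem:heat}, $\|e^{s\cB_0}F\|\le C\|F\|$ for all $s\ge0$.

\subsection{Proof of Proposition~\ref{prop:CH}}

By rotation invariance it suffices to work at the site $0$. We have $f'(X(0))=Z_0$ and $f(X(j))-f(X(0))=Z_0f(u_0^j)$. Expand $\cA f(X(0))$ and $(Lf(X))(0)$ as above. The terms of weight one cancel, leaving
\begin{equation}\label{eq:start}
\cA f(X(0))-(Lf(X))(0)=Z_0\big(F_2+F_3'+F_4'+O(\zeta^5)\big)\;.
\end{equation}
The subscripts here give the weights, and the three polynomials are local and reflection invariant. The number $\gamma_2$ enters them only through a term $-\gamma_2\eps^2$ in $F_4'$. Moreover $F_2=\mathcal Q+(c'-\gamma_1)\eps$, where $c'$ is a constant and
\[
\mathcal Q=\frac12D^2\bar a(0)[u_0,u_0]-\frac\theta2\sum_{j\in J}\nu_j(u_0^j)^2\;.
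\]
We remove the three terms in turn by correctors $\chi^{(2)},\chi^{(3)},\chi^{(4)}$ of the corresponding weights.

\medskip\noindent
\emph{Weight two.} Regard $\mathcal Q$ as a quadratic form on the line, with kernel $K$ and symbol
\[
\hat K(\xi_1,\xi_2)=\sum_{b,b'}K(b,b')e^{\mathrm i(b\xi_1+b'\xi_2)}\;.
\]
Setting $v\equiv1$ gives $\hat K(0,0)=\lambda-\theta\nu=0$; this is the reason for the choice of $\theta$. So $\hat K(\xi,-\xi)$ is an even trigonometric polynomial vanishing at $0$. By Assumption~\ref{ass:sym}(ii),
\[
\frac{\hat K(\xi,-\xi)}{2\ell(\xi)}=\sum_{m\in\Z}d_me^{\mathrm im\xi}
\]
with real, even, rapidly decaying $d_m$. Let $\chi^{(2)}$ be the average of $\sum_md_mv_{1/2}v_{m+1/2}$ and its reflection.

The operator $B$ multiplies symbols by $-\ell(\xi_1)-\ell(\xi_2)$. Therefore the symbol of $\mathcal Q+B\chi^{(2)}$ vanishes on the lines $\xi_1+\xi_2\in2\pi\Z$. By symmetry of the kernel and reflection invariance, this symbol is invariant under $(\xi_1,\xi_2)\mapsto(-\xi_2,-\xi_1)$, so it vanishes on those lines to second order. Dividing by $2\cos(\xi_1+\xi_2)-2$, we find a reflection invariant quadratic form $q$ with rapidly decaying kernel such that
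\[
\mathcal Q+B\chi^{(2)}=q_1+q_{-1}-2q_0=(\Delta q)_0\;.
\]

Now evaluate $\chi^{(2)}$ and $q$ on $N$-periodic $v$. They become local polynomials on the ring, and the last identity persists. The difference $\cB_0\chi^{(2)}-B\chi^{(2)}$ is $\eps$ times a number that converges faster than any power of $N$. Hence we can choose $\gamma_1=c_1+O(\eps)$ so that $F_2+\cB_0\chi^{(2)}=(\Delta q)_0$. Finally,
\begin{equation}\label{eq:parts2}
Z_0(\Delta q)_0=\Delta(Zq)(0)-Z_0\big\{(e^{\theta v_{1/2}}-1)q_1+(e^{-\theta v_{-1/2}}-1)q_{-1}\big\}\;.
\end{equation}

\medskip\noindent
\emph{Weight three.} After adding $Z_0\chi^{(2)}$ to $f(X(0))$ and using~\eqref{eq:graded} and~\eqref{eq:parts2}, the term of weight three is
\[
F_3=F_3'+\cB_1\chi^{(2)}-\theta(v_{1/2}q_1-v_{-1/2}q_{-1})\;.
\]
It is local and reflection invariant. So $F_3$ is the Wick ordering of a polynomial with local kernels $K_3$ and $K_1$ that are odd under $b\mapsto-b$. Lift them to odd symmetric kernels on the line, supported in $|b_j|\le N/2$. Their moments of order $0$ and $2$ vanish by oddness. The first moment $m_n=\sum_bb_jK_n(b)$ does not depend on $j$. Put
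\[
\eta_b=m_3\,\wick{v_b^3}+m_1\eps v_b\;,\qquad\tilde F_3=F_3-(\eta_{1/2}-\eta_{-1/2})\;.
\]
The lifted Wick kernels of $\tilde F_3$ annihilate all polynomials of degree at most two and have bounded third moments. By the discrete Taylor formula, they are sums of third order differences of kernels bounded in $\ell^1$. So~\eqref{eq:mehler} and Lemma~\ref{lem:heat} give $\|e^{s\cB_0}\tilde F_3\|\le C(1+s)^{-3/2}$. Therefore
\[
\chi^{(3)}=\int_0^\infty e^{s\cB_0}\tilde F_3\dd s\qquad\text{satisfies}\qquad\|\chi^{(3)}\|\le C\;,\quad\cB_0\chi^{(3)}=-\tilde F_3\;.
\]
With $E^1(i)=Z_i\eta_{i+1/2}=O(\zeta^3)$, what is left of $Z_0F_3$ is
\begin{equation}\label{eq:parts3}
Z_0(\eta_{1/2}-\eta_{-1/2})=\nabla E^1(0)+Z_0(e^{-\theta v_{-1/2}}-1)\eta_{-1/2}\;.
\end{equation}

\medskip\noindent
\emph{Weight four.} Let $F_4$ be the sum of $F_4'$, $\cB_2\chi^{(2)}$, $\cB_1\chi^{(3)}$, and the parts of weight four in the last terms of~\eqref{eq:parts2} and~\eqref{eq:parts3}, with the factor $Z_0$ removed. Then $F_4+\gamma_2\eps^2$ does not depend on $\gamma_2$ and has bounded norm. Choose $\gamma_2=O(1)$ so that the Wick expansion of $F_4$ has no constant term, and set
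\[
\chi^{(4)}=\int_0^\tau e^{s\cB_0}F_4\dd s\;,\qquad\text{so that}\qquad\|\chi^{(4)}\|\le C\tau\;,\quad F_4+\cB_0\chi^{(4)}=e^{\tau\cB_0}F_4\;.
\]

Let $p$ be the kernel of $e^{\tau L}$ on $\Z$. On $\cX_M$, summation by parts and Lemma~\ref{lem:heat} give
\[
|e^{\tau L}v|\le C\zeta\sum_j|\nabla p(j)|(1+|j|)^{1/2}\le C\zeta\tau^{-1/4}\;.
\]
The right-hand side of~\eqref{eq:mehler} at $s=\tau$ is a sum of products of such factors and of contractions. Each contraction is a value of $\eps e^{2\tau L}\Gamma$, and so is $O(\zeta^2\tau^{-1/2})$. Since $F_4$ has only Wick degrees $2$ and $4$, it follows that $|e^{\tau\cB_0}F_4|\le C\zeta^4\tau^{-1/2}$.

\medskip\noindent
\emph{Conclusion.} Let $\chi=\chi^{(2)}+\chi^{(3)}+\chi^{(4)}$ and $\Psi_i=f(X(i))+Z_i\chi_i$. Part~(a) follows from the bounds on the norms of the three correctors, since $\tau\zeta^2\le1$. Adding the identities above, we obtain
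\[
\cA\Psi=Lf(X)+\Delta(Zq)+\nabla E^1+E^0\;,\qquad|E^0|\le C\zeta^4(\tau^{-1/2}+\tau\zeta)\le CN^{-25/12}\;.
\]
As $Lf(X)=L\Psi-\Delta L'(Z\chi)$, part~(b) holds with $E^2=Zq-L'(Z\chi)$. \qed

\section{Proof of the main result}\label{sec:proof}

Take $\gamma$ and $\Psi$ from Proposition~\ref{prop:CH}. Set $C_N=N^2(\bar a(0)+\gamma)$, where $\bar a$ is the original average of Section~\ref{sec:statement}. This has the stated form, and with the convention of Section~\ref{sec:generator} we have $h_N(k/N^3,i/N)=X_k(i)$.

We may assume that $t_0$ is an integer. Fix $M>\sup|h_0|$. Let $k_*$ be the first $k$ such that $k=t_0N^3$, or $|X_k^\circ|>M$, or
\begin{equation}\label{eq:rough}
|X_k^\circ(i)-X_k^\circ(j)|>\zeta|i-j|^{1/2}\quad\text{for some }i,j\;.
\end{equation}
This is a stopping time, and it is positive for large $N$. By~\eqref{eq:pairbounds}, both $X_k$ and $X_k^\circ$ lie in $\cX_M$ for $k\le k_*$. Put $t_N=k_*/N^3$.

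Let $\cZ_k(i)$ be the process assigned to $\Psi_i$ by Proposition~\ref{prop:generator}, and let
\[
m_{k+1}=(\cZ_{k+1}-\E_k\cZ_{k+1})1_{k<k_*}\;,\qquad P=1+\eps L\;.
\]

\begin{lem}\label{lem:discrete}
For $k\le k_*$ we have $\cZ_k=f(X_k)+O(N^{-2/3})$. For $k<k_*$,
\begin{equation}\label{eq:discreteSHE}
\cZ_{k+1}=P\cZ_k+m_{k+1}+\eps(e_k^0+\nabla e_k^1+\Delta e_k^2)\;,
\end{equation}
where $|e_k^0|\le CN^{-25/12}$, $|e_k^1|\le C\zeta^3$ and $|e_k^2|\le CN^{-2/3}$. For deterministic $\phi\in\R^{\Z_N}$ and $p\ge2$,
\begin{equation}\label{eq:increment}
\|\phi\cdot m_{k+1}\|_{L^p}\le C_p\,\eps\big(|\phi|_2+N^{\kappa/4}|\phi|_\infty\big)\;.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:gen1} and Proposition~\ref{prop:CH}(a), $\cZ_k-\Psi(X_k)=O(\eps N^{\kappa/4}\tau)=O(N^{-2/3})$. This gives the first claim. It also shows that $\E_kL\Psi(X_k)-L\cZ_k$ is $\Delta$ applied to a term of size $O(N^{-2/3})$. Now~\eqref{eq:discreteSHE} follows from~\eqref{eq:gen2} and Proposition~\ref{prop:CH}(b), because $\eps^3N^{\kappa/4}\tau\le N^{-25/12}$.

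For~\eqref{eq:increment}, apply~\eqref{eq:gen3} to $\Phi=\sum_i\phi(i)\Psi_i$. By Proposition~\ref{prop:CH}(a) and Young's inequality, $|w|_2\le C|\phi|_2$ and $|w|_\infty\le C|\phi|_\infty$. Also $\|\Phi\|\le C\tau|\phi|_1\le C\tau N^{1/2}|\phi|_2$, and $\eps N^{\kappa/4}\tau N^{1/2}\le1$.
\end{proof}

\begin{lem}[Tightness]\label{lem:tight}
The stopped fields $h_N(\cdot\wedge t_N,\cdot)$ are tight in $C([0,t_0]\times\T)$. The probability that~\eqref{eq:rough} holds at $k=k_*$ tends to zero.
\end{lem}

\begin{proof}
Let $p_m$ be the kernel of $P^m$ on $\Z_N$, and define, for $n\le t_0N^3$,
\[
\cM_n=\sum_{k<n}P^{n-1-k}m_{k+1}\;,\qquad\cW_n=P^nf(X_0)+\cM_n\;.
\]
For $n\le k_*$ write $f(X_n)=\cW_n+\cE_n$. By Lemma~\ref{lem:heat}, the sum $\eps\sum_{m\le t_0N^3}|\nabla^jp_m|_1$ is $O(N^2)$, $O(N)$ and $O(\log N)$ for $j=0,1,2$ respectively. Iterating~\eqref{eq:discreteSHE}, we get
\begin{equation}\label{eq:E1}
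|\cE_n|\le C\big(N^{-1/12}+N\zeta^3+N^{-2/3}\log N\big)\to0\;.
\end{equation}
Placing one more difference on the kernel in the $e^0$ and $e^1$ terms, we get for $i\ne j$
\begin{equation}\label{eq:E2}
|\cE_n(i)-\cE_n(j)|\le C|i-j|\big(N^{-13/12}+\zeta^3\log N\big)+CN^{-2/3}\log N\le C(|i-j|/N)^{1/2}\;.
\end{equation}

Identify $(n,i)$ with $z=(t,x)=(n/N^3,i/N)$, and put $d(z,z')=|t-t'|^{1/3}+|x-x'|$. Distinct lattice points satisfy $d\ge1/N$. Burkholder's inequality, \eqref{eq:increment} and~\eqref{eq:sums} give
\[
\|\cM(z)-\cM(z')\|_{L^p}^2\le C_p\big(|x-x'|+|t-t'|^{1/2}+N^{\kappa/2-1}\log N\big)\le C_p\,d(z,z')^{1-2\kappa/3}\;.
\]
Let $\alpha=\frac12-\frac\kappa2$. By Kolmogorov's criterion with $p$ large, the $\alpha$-H\"older norm of $\cM$ with respect to $d$ is bounded in $L^p$, uniformly in $N$. The $\alpha$-H\"older norm of $P^nf(X_0)$ is bounded by Lemma~\ref{lem:heat} and the assumption on $h_0$. So the $\alpha$-H\"older norm $H_N$ of $\cW$ is bounded in probability.

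Since $f^{-1}$ is Lipschitz on $f([-M-1,M+1])$, tightness follows from~\eqref{eq:E1}. By~\eqref{eq:E2} and~\eqref{eq:pairbounds}, for $n\le k_*$,
\[
|X_n^\circ(i)-X_n^\circ(j)|\le C(1+H_N)(|i-j|/N)^\alpha\le C(1+H_N)N^{-\kappa/2}\,\zeta|i-j|^{1/2}\;.
\]
This proves the second claim.
\end{proof}

Next we compute the drift and the quadratic variation. For $\phi\in C^\infty(\T)$ and a function $g$ on $\Z_N$, write $\langle g,\phi\rangle_N=N^{-1}\sum_ig(i)\phi(i/N)$.

\begin{lem}\label{lem:limitgen}
Let $\Phi=\langle\Psi,\phi\rangle_N$. Uniformly on $\cX_M$,
\[
N^2\cA\Phi=\nu\langle f(X),\phi''\rangle_N+o(1)\;,\qquad
N^2\big(\cA(\Phi^2)-2\Phi\cA\Phi\big)=\sigma^2\langle Z^2,\phi^2\rangle_N+o(1)\;.
\]
\end{lem}

\begin{proof}
The first formula follows from Proposition~\ref{prop:CH} by summation by parts, since $N^2|E^0|$, $N|E^1|$ and $|E^2|$ all tend to zero.

By Lemma~\ref{lem:structure}, $\cA(\Phi^2)-2\Phi\cA\Phi$ equals
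\[
\eps\sum_i\sigma^2(u_i)(\partial_i\Phi)^2+\eps(\cA_1\Phi)^2
+2\eps^2\sum_{i,l}c_3^{il}\,\partial_i\Phi\,\partial_l\Phi+6\eps^2\sum_{i,j,l}c_3^{ijl}\,\partial_i\partial_j\Phi\,\partial_l\Phi\;.
\]
Proposition~\ref{prop:CH}(a) gives $N\partial_i\Phi=\phi(i/N)Z_i+O(\zeta)$ and $\|\Phi\|_X\le C\tau$. So the first term is $\eps^2(\sigma^2\langle Z^2,\phi^2\rangle_N+o(1))$. Next, $\cA_1\Phi=\cA\Phi+O(\eps\tau)=O(\eps\tau)$, so the second term is $O(\eps^3\tau^2)=o(\eps^2)$.

In the last two sums, the indices $l$ within distance $2R$ of another index contribute $O(\tau/N)$, because $\partial_l\Phi=O(1/N)$. For the remaining $l$, the coefficient is $O(\zeta)$ by Lemma~\ref{lem:structure}(c), and they contribute $O(\tau\zeta)$. Both bounds tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:tight}, every subsequence has a further subsequence along which $(h_N(\cdot\wedge t_N,\cdot),t_N)$ converges in law to some $(h^*,t_*)$. Put $\Theta^*=f(h^*)$.

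Let $\Phi$ be as in Lemma~\ref{lem:limitgen}, and let $\Xi$ be either $\Phi$ or $\Phi^2$. Then $\|\Xi\|_X\le C\tau^2$ on $\cX_M$. The process
\[
\hat\Xi_{n\wedge k_*}-\sum_{k<n\wedge k_*}(\E_k\hat\Xi_{k+1}-\hat\Xi_k)
\]
is a martingale. The errors in~\eqref{eq:gen2} add up to $O(N^3\eps^4N^{\kappa/4}\tau^2)=o(1)$, and the error in~\eqref{eq:gen1} is also $o(1)$. By Lemma~\ref{lem:limitgen}, these martingales are uniformly bounded. Up to an error $O(\eps)$, the stopped field and the stopped time are adapted to $\cF_{\lfloor tN^3\rfloor}$.

We can therefore pass to the limit. In the filtration generated by $(h^*(t),t\wedge t_*)$, made right-continuous, both
\[
M_t^\phi=\langle\Theta_t^*-\Theta_0^*,\phi\rangle-\nu\int_0^{t\wedge t_*}\langle\Theta_s^*,\phi''\rangle\dd s
\]
and
\[
\langle\Theta_t^*,\phi\rangle^2-\int_0^{t\wedge t_*}\Big\{2\nu\langle\Theta_s^*,\phi\rangle\langle\Theta_s^*,\phi''\rangle+\sigma^2\big\langle(1+\theta\Theta_s^*)^2,\phi^2\big\rangle\Big\}\dd s
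\]
are continuous martingales. By It\^o's formula,
\[
[M^\phi]_t=\sigma^2\int_0^{t\wedge t_*}\big\langle(1+\theta\Theta_s^*)^2,\phi^2\big\rangle\dd s\;.
\]
By the martingale representation theorem~\cite{DZ}, on an extension of the probability space there is a cylindrical Wiener process $W$ such that $\Theta^*$ solves~\eqref{eq:SHE} on $[0,t_*]$. Let $h$ be the Cole--Hopf solution driven by $W$. Pathwise uniqueness gives $h^*=h(\cdot\wedge t_*,\cdot)$.

It remains to remove the stopping. Let $\pi_M=\PP(\sup_{[0,t_0]\times\T}|h|\ge M-1)$, which tends to $0$ as $M\to\infty$. If $t_N<t_0$, then either~\eqref{eq:rough} holds at $k_*$, or the stopped field has supremum norm at least $M-1$. By Lemma~\ref{lem:tight} and the portmanteau theorem, along the subsequence,
\[
\PP(t_*<t_0)\le\limsup_N\PP(t_N<t_0)\le\PP(\sup|h^*|\ge M-1)\le\pi_M\;.
\]
Hence, for every bounded continuous $F:C([0,t_0]\times\T)\to\R$,
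\[
\limsup_{N\to\infty}|\E F(h_N)-\E F(h)|\le4\pi_M\sup|F|\;.
\]
The constants $C_N$ do not depend on $M$, so letting $M\to\infty$ completes the proof.
\end{proof}

\appendix
\section{Heat kernel bounds}\label{app:heat}

The kernels below need not be positive, so we give the Fourier argument. Write $\langle s\rangle=1+s$.

\begin{lem}\label{lem:heat}
Let $p$ be the kernel on $\Z$ of $e^{sL}$, or of $(1+\eps L)^m$ with $s=\eps m$ and $\eps$ small. Then $\sum_ip(i)=1$ and, for every integer $n\ge0$ and every $\beta\ge0$,
\[
\sum_i|\nabla^np(i)|(1+|i|)^\beta\le C\langle s\rangle^{(\beta-n)/2}\;.
\]
The same holds for the periodization of $p$ on $\Z_N$. For $s\le t_0N^2$, the periodization also satisfies $|p|_\infty\le C\langle s\rangle^{-1/2}$ and $|\nabla^np|_2\le C\langle s\rangle^{-n/2-1/4}$.
\end{lem}

\begin{proof}
The Fourier transform $\hat p(\xi)$ is $e^{-s\ell(\xi)}$ or $(1-\eps\ell(\xi))^m$. On $[-\pi,\pi]$ we have $\ell(\xi)\ge c\xi^2$ and $|\ell'(\xi)|\le C|\xi|$. Hence, for all $j\ge0$,
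\[
\big|\partial_\xi^j\big\{(1-e^{-\mathrm i\xi})^n\hat p(\xi)\big\}\big|\le C\langle s\rangle^{(j-n)/2}e^{-c's\xi^2}\;.
\]
Integrating by parts in the inversion formula gives
\[
|\nabla^np(i)|\le C_j\langle s\rangle^{-(n+1)/2}\big(1+|i|\langle s\rangle^{-1/2}\big)^{-j}\;.
\]
All the claims follow by summation.
\end{proof}

Let $p_m$ be the kernel of $P^m$ on $\Z_N$, with $p_m=0$ for $m<0$. Put $s=\eps m$ and $s'=\eps m'$, where $m'\ge0$. For $m\ge0$ we have $p_{m+1}-p_m=\eps L'\Delta p_m$. So, for $m\ge0$ and $m+m'\le t_0N^3$, the lemma gives
\[
|p_m(\cdot+j)-p_m|_2^2\le C\min\big(\langle s\rangle^{-1/2},j^2\langle s\rangle^{-3/2}\big)\;,\qquad
|p_{m+m'}-p_m|_2^2\le C\min\big(\langle s\rangle^{-1/2},s'^2\langle s\rangle^{-5/2}\big)\;.
\]
Summing over all $m\in\Z$ for which the time indices are at most $t_0N^3$, we obtain
\begin{equation}\label{eq:sums}
\begin{gathered}
\eps\sum_m|p_m(\cdot+j)-p_m|_2^2\le C|j|\;,\qquad
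\eps\sum_m|p_{m+m'}-p_m|_2^2\le C(\eps m')^{1/2}\;,\\
\eps\sum_m|p_m|_\infty^2\le C\log N\;.
\end{gathered}
\end{equation}

\end{document}
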